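\documentclass[12pt,leqno]{article}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newenvironment{stmt}[1]{\par\addvspace{10pt}\refstepcounter{equation}%
 \noindent{\bf(\theequation) #1.}\ \itshape}{\par\addvspace{10pt}}
\newenvironment{rmk}[1]{\par\addvspace{10pt}\refstepcounter{equation}%
 \noindent{\bf(\theequation) #1.}\ }{\par\addvspace{10pt}}
\newcommand{\re}[1]{{\bf(\ref{#1})}}
\newcommand{\pf}{\noindent{\em Proof}. }
\newcommand{\fp}{\ $\Box$\par\addvspace{6pt}}
\newcommand{\A}{\mathbb A}
\newcommand{\G}{\mathbb G}
\newcommand{\N}{\mathbb N}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\fA}{\mathfrak A}
\newcommand{\BB}{\mathfrak B}
\newcommand{\FF}{\mathfrak F}
\newcommand{\PP}{\mathfrak P}
\newcommand{\g}{\mathfrak g}
\newcommand{\ft}{\mathfrak t}
\newcommand{\X}{\mathcal X}
\newcommand{\co}{\mathcal O}
\newcommand{\Mo}{\mathcal M_{g,n}}
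\newcommand{\Mb}{\overline{\mathcal M}_{g,n}}
\newcommand{\Ub}{\overline{U}_G}
\newcommand{\al}{\alpha}
\newcommand{\be}{\beta}
\newcommand{\ga}{\gamma}
\newcommand{\la}{\lambda}
\newcommand{\La}{\Lambda}
\newcommand{\si}{\sigma}
\newcommand{\ep}{\varepsilon}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Der}{Der}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Isom}{Isom}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Log}{Log}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\Spec}{Spec}

\begin{document}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\noindent
{\LARGE\bf Normal crossings degenerations of moduli}\vspace{7pt}\\
{\LARGE\bf of principal bundles over all stable curves}

\bigskip

\begin{quote}\small
{\bf Abstract.} Let $G$ be an almost simple group in characteristic zero.
We extend the stack of $G$-bundles on smooth curves to a smooth modular
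stack over the whole of $\Mb$. It is log smooth over $\Mb$, and its
boundary is a divisor with normal crossings governed by the faces of the
Weyl alcove. Its semistable locus has a projective good moduli space. This
extends Gieseker's degeneration to all such groups and all stable curves.
For simply connected $G$ and generic small parabolic weights, we also
obtain proper orbifolds with normal crossings boundary, locally on $\Mb$.
\end{quote}

\bigskip

\noindent
Let $G$ be a connected almost simple group over an algebraically closed
field $k$ of characteristic zero. When a smooth curve acquires nodes, its
$G$-bundles need not have $G$-bundles as limits. It is a long-standing
problem to supply limits so that the moduli space remains projective while
the moduli stack acquires nothing worse than normal crossings.

For vector bundles the answer is known. Gieseker \cite{gie} in rank two,
and Nagaraj-Seshadri \cite{ns} and Kausz \cite{kausz} in any rank, replace
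a node by a chain of projective lines. Schmitt \cite{schmitt-hilb} carried
this out over the whole moduli space of stable curves.

For other groups there are two kinds of partial answer. The first uses
torsion-free sheaves with extra structure. It goes back to Faltings
\cite{faltings} and Schmitt \cite{schmitt-nodal}. In the work of Mu\~noz
Casta\~neda and Schmitt \cite{mc,mcs} it yields projective moduli spaces
over $\overline{\mathcal M}_g$; see also Wilson \cite{wilson}. These
constructions do not give normal crossings, even for vector bundles.

The second follows Gieseker, for simply connected $G$ and a one-parameter
family of curves acquiring a single node. Solis \cite{solis} defined a
stack of bundles on twisted chains which satisfies the existence part of
the valuative criterion. When the nodal curve is irreducible, Balaji
\cite{balaji} constructed a regular stack with normal crossings special
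fiber, together with a proper moduli space. Mu\~noz Casta\~neda and Schmitt
\cite[Introduction]{mcs} ask how far Balaji's results extend to reducible
curves, and whether there is an analogue of \cite{schmitt-hilb}.

We treat all stable curves simultaneously, and all isogeny types of $G$.

\medskip

\noindent{\bf Theorem A.} {\it Let $2g-2+n>0$. The stack $\BB\to\Mb$ of
alcove bundles, defined in \re{alcove}, has the following properties.

{\rm(a)} It is a smooth Artin stack, flat and log smooth over $\Mb$. Over
$\Mo$ it is the stack of all $G$-bundles, and the complement of this locus
is a divisor with normal crossings.

{\rm(b)} It has an open substack $\BB^{ss}$, consisting over $\Mo$ of the
semistable $G$-bundles, with a relative good moduli space $\Ub$. This is
projective and flat over $\Mb$ and has rational singularities.}

\medskip

The boundary multiplicities are the denominators of the vertices of the
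alcove, so the fibers of $\BB$ are usually not reduced. The stack $\BB$
involves no choices. Semistability on singular curves is defined by
geometric invariant theory and uses one large integer $\ell$; we do not
prove that it is independent of $\ell$.

\medskip

\noindent{\it The moduli problem.}
Martens and Thaddeus \cite{mt} compactify $G$ by means of equivariant
bundles on chains, whose cocharacters at the nodes are required to span a
cone of a fan. Solis \cite{solis} uses faces of the alcove in place of
cones, and so do we. But a chain imposes an order on the vertices of the
face. Over $\Mb$, monodromy exchanges the two branches of a node and
reverses this order.

We therefore use no chain. We factor the smoothing parameter of a node as
$xy=\prod t_i^{m_i}$ and adjoin new coordinates with
\[ a_ib_i=t_i,\qquad x=\prod a_i^{m_i},\qquad y=\prod b_i^{m_i}, \]
modulo the diagonalizable group of their ambiguities, as in Cox's
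construction of toric varieties \cite{cox}. The result is an Artin stack
over the stable curve, which we call a {\it Cox curve}. It contains the
chains for all orderings as open substacks. An {\it alcove bundle} is a
$G$-bundle on a Cox curve whose isotropy at each node is given by the
vertices of a face of the alcove.

The direct image of the adjoint bundle is a torsion-free sheaf of Lie
algebras on the stable curve. The main point is that this sheaf determines
the alcove bundle up to finite ambiguity. This is an affine counterpart of
the embedding of the wonderful compactification in a Grassmannian of
subalgebras of $\g\oplus\g$ \cite{dp}. It lets us take projectivity from
the first approach above and smoothness from the second.

\medskip

\noindent{\it Summary of the paper.}
Cox curves are constructed in \S1. In \S2 we define alcove bundles and
prove Theorem A(a). The adjoint sheaf and its derivations are computed in
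\S3. In \S4 we show that a bundle given away from the nodes of a
one-parameter family extends uniquely, after base change, to an alcove
bundle. Semistability is defined in \S5, and Theorem A(b) is proved in
\S6. In \S7 we add a parabolic structure to obtain proper orbifolds.
Lastly, \S8 compares Cox curves with chains.

\medskip

\noindent{\it Notation.}
We fix a maximal torus $T\subset G$, with Lie algebra $\ft\subset\g$,
cocharacter lattice $\La$, and Weyl group $W$. The center of $G$ is $Z_G$,
and $r=\dim\g$. For tuples $h=(h_i)$ and $m=(m_i)$ we write
$h^m=\prod h_i^{m_i}$, and likewise $h^\be=\prod\be_i(h_i)\in T$ for a
tuple $\be$ of cocharacters. If $C\to S$ is a nodal curve, $C^\circ$ is the
locus where it is smooth over $S$.

\section{Cox curves}

\begin{rmk}{Example}\label{model}
Let $I$ be a nonempty finite set and $m\in\Z_{>0}^I$. Put
\[ D=\{h\in\G_m^I\mid h^m=1\}, \]
a diagonalizable group with character group $\Z^I/\Z m$. Given a
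$k$-algebra $A$ and $t\in A^I$, let
\[ A_I=A[a_i,b_i\mid i\in I]/(a_ib_i-t_i), \]
and let $D$ act on its spectrum by $h(a,b)=(ha,h^{-1}b)$.

The ring $A_I$ is graded by $\Z^I$. Its piece of degree $\ga$ is free over
$A$ on $a^{\ga^+}b^{\ga^-}$, where $\ga^\pm$ are the positive and negative
parts of $\ga$. Hence
\[ A_I^D=A[x,y]/(xy-t^m),\qquad x=a^m,\quad y=b^m. \]
The {\it local model} is the morphism $[\Spec A_I/D]\to\Spec A_I^D$. It is
a good moduli space, its source is flat over $A$, and it is an isomorphism
where $x\ne0$ or $y\neq0$. Over a geometric point with $x=y=0$ and $t=0$,
the unique closed point is $a=b=0$, with stabilizer $D$. If $|I|>1$ and
some $t_j$ is a unit, then setting $a_j=1$ identifies the local model with
the one for $I\setminus\{j\}$.
\end{rmk}

Logarithmic structures provide a convenient way to glue the local models.
The base $S$ of a nodal curve $C$ has a canonical log structure $M^0$
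\cite{kato}. Its characteristic monoid at a geometric point is
$\bigoplus_e\N$, summed over the nodes $e$ of the fiber, and the generators
correspond to the smoothing parameters. The marked points are not included
in any of our log structures.

\begin{rmk}{Definition}
A {\it factorization} of a stable curve $C\to S$ is a morphism $M^0\to M$
of fine log structures on $S$ whose effect on characteristic monoids, at
each geometric point, has the form
\[ \bigoplus_e\bigl(\N\to\N^{I_e},\ 1\mapsto m_e\bigr) \]
with $I_e\neq\emptyset$ and $m_e\in\Z_{>0}^{I_e}$. We write $D_e$ for the
group attached to $m_e$ in \re{model}.
\end{rmk}

We use the following results of Olsson \cite[1.1, 3.2, \S5]{olsson}. For a
fine log scheme or stack $X$, the fine log structures receiving a morphism
from that of $X$ form an algebraic stack $\Log_X$, locally of finite
presentation over $X$ with finitely presented diagonal. If $Q$ is a chart
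for $X$ and $Q\to P$ is a homomorphism of fine monoids, there is a
representable \'etale morphism
\begin{equation}\label{chart}
X\times_{\mathcal A_Q}\mathcal A_P\longrightarrow\Log_X,\qquad
\mathcal A_P=[\Spec k[P]/\Spec k[P^{\rm gp}]].
\end{equation}
Its fiber over a geometric point with characteristic monoid $P'$ is the set
of homomorphisms $P\to P'$ under $Q$ that are quotients by a face.

\begin{stmt}{Proposition}\label{fact}
Stable curves with a factorization form a smooth quasi-separated Artin
stack $\fA$, which equals $\Mo$ over $\Mo$. It has smooth charts
\[ U\times_{\prod_e\A^1}\prod_e\A^{I_e}, \]
where $U\to\Mb$ is \'etale, $U\to\prod_e\A^1$ is the smooth morphism given
by smoothing parameters, and $\A^{I_e}\to\A^1$ is $t\mapsto t^{m_e}$.
\end{stmt}

\pf Near a given geometric point, the characteristic monoids are obtained
by deleting elements from the sets $I_e$, and the node $e$ is smoothed
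exactly when $I_e$ becomes empty. So $\fA$ is open in $\Log_{\Mb}$. It is
covered by the morphisms \re{chart} for $\bigoplus\N\to\bigoplus\N^{I_e}$.
Since $\G_m^{I_e}\to\G_m$ is surjective, the source of such a morphism is
the quotient of the displayed scheme by the smooth group $\prod D_e$. That
scheme is smooth over $\prod\A^{I_e}$. \fp

\begin{stmt}{Proposition}\label{cox}
A stable curve $C\to S$ with a factorization $M$ functorially determines a
stack $\pi:\X\to C$, compatibly with base change. The morphism $\pi$ is an
isomorphism over $C^\circ$, and \'etale locally near a node $e$ it is the
local model for $m_e$.
\end{stmt}

We call $\X$ the {\it Cox curve}. It is flat over $S$, has affine diagonal,
and has $C$ as its good moduli space.

\smallskip

\pf Give $C$ the log structure obtained from the canonical one by pushing
out along $M^0\to M$. Near a node, choose coordinates with $xy=t^m$. Apart
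from a free summand coming from the other nodes, which we suppress, a chart
is the monoid $Q$ generated by the $t_i$, $x$ and $y$ subject to this
relation. Let $P$ be free on the $a_i$ and $b_i$, and define $Q\to P$ by
the formulas of \re{model}. Then $Q^{\rm gp}\to P^{\rm gp}$ is injective
with cokernel $\Z^I/\Z m$. So $C\times_{\mathcal A_Q}\mathcal A_P$ is the
local model.

We claim that its \'etale morphism \re{chart} to $\Log_C$ is an open
immersion. It suffices to show that a quotient by a face $\phi:P\to P'$ is
determined by its restriction to $Q$. Now $\phi(a_i)$ is the unique basis
element of $P'$ occurring in both $\phi(t_i)$ and $\phi(x)$ if there is
one, and is trivial otherwise. Likewise $\phi(b_i)$ is determined by
$\phi(t_i)$ and $\phi(y)$. This proves the claim.

The image is described by characteristic monoids alone, symmetrically in
$x$ and $y$. By \re{model} the description is the same whichever nearby
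node it is based at, and over $C^\circ$ it gives the locus where the log
structure is that of $C$. So these open substacks of $\Log_C$ glue. \fp

\section{Alcove bundles}

\begin{rmk}{Notation}
The hyperplanes $\al=j$, for $\al$ a root and $j\in\Z$, partition $\La_\Q$
into {\it facets}. Since $\g$ is simple, the facets are open simplices.
They are permuted, with finitely many orbits, by
$\widetilde W=\La\rtimes W$. Each vertex is uniquely of the form $\be/m$
with $(\be,m)$ primitive in $\La\times\Z$ and $m>0$.
\end{rmk}

\begin{rmk}{Example}\label{Ebeta}
For $\be\in\La^I$, let $E_\be$ be the $G$-bundle on the local model whose
sections are the maps $\phi$ to $G$ with $\phi(hz)=h^\be\phi(z)$ for
$h\in D$. It has the section $a^\be$ where $x\neq0$ and the section
$b^{-\be}$ where $y\neq0$, and their ratio is $t^\be$.

An element $(\nu,w)\in\widetilde W$ takes $\be$ to
$\be'=(w\be_i+m_i\nu)_i$. Left multiplication by any representative of $w$
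in $N(T)$ is an isomorphism $E_\be\to E_{\be'}$.
\end{rmk}

\begin{rmk}{Definition}\label{alcove}
Let $E$ be a $G$-bundle on a Cox curve. Its {\it type} at a node of a
geometric fiber is the conjugacy class of homomorphisms $D\to G$ given by
its restriction to the closed point over the node. We call $(C,M,E)$ an
{\it alcove bundle} if each type is that of some $E_\be$, where the
$(\be_i,m_i)$ are primitive and $i\mapsto\be_i/m_i$ is a bijection from $I$
to the vertices of a facet $\si$. Let $\BB$ be the stack of alcove bundles.
\end{rmk}

\begin{stmt}{Lemma}\label{rigid}
Over an excellent base, two $G$-bundles on a Cox curve with the same type
at a node are isomorphic over an \'etale neighborhood of that node in $C$.
\end{stmt}

\pf Let $\co$ be the strict henselization of $C$ at the node, and write
$\X\times_C\Spec\co=[\Spec\co'/D]$. Let $\mathfrak m\subset\co'$ be the
maximal ideal of the fixed point over the node. The isomorphisms between
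the two bundles form a smooth affine $\co'$-scheme with an action of $D$,
and we need an equivariant section.

There is one modulo $\mathfrak m$ by hypothesis. It lifts successively
modulo all powers of $\mathfrak m$, by smoothness and the vanishing of
$H^1(D,-)$. Choose homogeneous generators and relations for this scheme.
An equivariant section is then a finite collection of elements of weight
spaces of $\co'$, subject to finitely many polynomial equations. These
weight spaces are finite $\co$-modules, and the $\mathfrak m$-adic topology
induces on them the topology of the maximal ideal of $\co$. Thus a finite
system of polynomial equations over $\co$ has a solution in the completion.
By Artin approximation it has one in $\co$. \fp

\begin{stmt}{Theorem}\label{smooth}
The stack $\BB$ is algebraic and quasi-separated, and $\BB\to\fA$ is
smooth. Consequently Theorem {\rm A(a)} holds.
\end{stmt}

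\pf Suppose that a flat stack of finite type with affine diagonal has a
good moduli space proper over the base. By Alper-Hall-Rydh
\cite[Theorem 5.10]{ahr}, its morphisms to $BG$ form an algebraic stack,
locally of finite type with affine diagonal. This applies to the Cox curve
over any chart of $\fA$. The resulting stack is smooth over $\fA$, because
the obstructions lie in
\[ H^2(\X,\ad E)=H^2(C,\pi_*\ad E)=0. \]

The alcove condition is open. Indeed, by \re{rigid} a bundle satisfying it
on one fiber is $E_\be$ near each node of that fiber. At a neighboring
node, where exactly the $t_i$ with $i\in I'$ vanish, its type is given by
$(\be_i)_{i\in I'}$. This corresponds to a face of $\si$.

Theorem A(a) now follows from the charts of \re{fact}. \fp

\section{The adjoint sheaf}

The {\it adjoint sheaf} of an alcove bundle is $F=\pi_*\ad E$. Locally
$\pi_*$ takes invariants under a diagonalizable group. So $F$ is coherent,
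flat over the base, and compatible with base change. It is a sheaf of Lie
algebras, and every invariant multilinear form on $\g$ induces an
$\co_C$-valued form on $F$.

In this section the base is an algebraically closed field $K$. Near a node
we identify $E$ with $E_\be$, and write $\si$ for the facet, $\co$ for the
henselian local ring of $C$, and $\widetilde\co$ for its normalization.

\begin{stmt}{Proposition}\label{tf}
At a node, $F=(\ft\otimes\co)\oplus\bigoplus_\al F_\al$, where
$F_\al\cong\co$ if the root $\al$ takes a constant integer value on $\si$,
and $F_\al\cong\widetilde\co$ otherwise. In particular $F$ is torsion-free.
\end{stmt}

\pf The summand $F_\al$ consists of the functions of weight
$(\al(\be_i))_i\in\Z^I/\Z m$. On the closure of $\si$, the values of $\al$
lie between two consecutive integers. So this weight has a representative
$\ga\neq m$ with $0\le\ga_i\le m_i$ for all $i$, and $\ga=0$ exactly when
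$\al$ is a constant integer on $\si$. In that case $F_\al=\co$.

Otherwise the weight space in the local model has the basis $x^ja^\ga$,
$y^jb^{m-\ga}$ for $j\geq0$. Since $t=0$, we have
$ya^\ga=t^\ga b^{m-\ga}=0$ and $xb^{m-\ga}=t^{m-\ga}a^\ga=0$. So the weight
space is $K[x]\oplus K[y]$. \fp

The infinitesimal automorphisms of the factorization $M$, with $C$ fixed,
form the space $\bigoplus_e\Lie D_e$. An element $z\in\Lie D_e$ acts on the
local model at $e$ by $(a,b)\mapsto(a,(1+\ep z)b)$, up to the sign of $z$.
Let $\mathcal D$ be the \'etale sheaf on $C$ whose sections consist of such
a $z$ at each node, together with a lifting to $E$ of the resulting
infinitesimal automorphism of $\X$.

\begin{stmt}{Proposition}\label{der}
The natural map $\mathcal D\to\Der_{\co_C}(F)$ is an isomorphism.
\end{stmt}

\pf Over $C^\circ$ both sheaves equal $F$, since $\g$ is semisimple. So we
work at a node.

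Since $F$ is torsion-free, $\Der(F)$ is the normalizer of $F$ in
$F\otimes\mathcal K$, where $\mathcal K$ is the total ring of fractions of
$\co$. Let $X=X_0+\sum X_\al$ be an element of the normalizer, decomposed
into root spaces. Bracketing with $\ft\subset F$ shows that every $X_\al$
lies in $F$. So $X_0\in\ft\otimes\mathcal K$ normalizes $F$, which means
that $\al(X_0)F_\al\subset F_\al$ for all $\al$.

By \re{tf}, this says that $X_0\in\ft\otimes\widetilde\co$, and that the
difference of its values at the two points over the node is killed by each
root that is a constant integer on $\si$. The affine span of a facet is the
intersection of the hyperplanes containing it. Hence this difference
identifies $\Der(F)/F$ with the subspace $\ft_\si\subset\ft$ parallel to
$\si$.

The automorphism defined by $z\in\Lie D$ commutes with $D$, so it lifts
tautologically to $E_\be$. Hence $\mathcal D/F=\Lie D$. The lifting fixes
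the section $a^\be$ and multiplies $b^{-\be}$ by $(1+\ep z)^{-\be}$. So, up
to sign, the map $\mathcal D/F\to\Der(F)/F$ is
\[ \Bigl\{z\in K^I\Bigm|\sum m_iz_i=0\Bigr\}\longrightarrow\ft_\si,
\qquad z\longmapsto\sum m_iz_i\cdot\frac{\be_i}{m_i}. \]
This is bijective, because the $\be_i/m_i$ are the vertices of the simplex
$\si$. \fp

\begin{stmt}{Corollary}\label{unram}
Let $E_\ep$ be a deformation of $E$ over $K[\ep]/(\ep^2)$, with $(C,M)$
constant. Every trivialization $\theta$ of the induced deformation of the
sheaf of Lie algebras $F$ comes from a unique trivialization of the
deformation $(C,M,E_\ep)$ that is the identity on $C$.
\end{stmt}

\pf As $\pi_*$ is exact, $E_\ep$ is trivial locally on $C$. A local
trivialization induces one of the deformation of $F$, and this differs from
$\theta$ by a derivation. By \re{der} there is a unique section of
$\mathcal D$ correcting the difference. The corrected trivializations glue,
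by their uniqueness. \fp

\section{Bundles on a punctured surface}

Let $R=K[[s]]$ with $K$ algebraically closed, and let $C\to\Spec R$ be a
stable curve with smooth generic fiber. Then $C^\circ$ is the complement of
finitely many points in a normal surface. As in the valuative arguments of
\cite{mt,solis}, we study limits by reducing to $T$. The reduction uses the
cyclic cover of a node, a device familiar from \cite{faltings,solis,balaji}.

\begin{rmk}{Notation}\label{punct}
At a node, $C$ has the equation $xy=s^c$. Let $\co$ be its henselian local
ring and $P$ the punctured spectrum. For $\la\in\La$, let $P_\la$ be the
$G$-bundle on $P$ glued from trivial bundles on $x\neq0$ and $y\neq0$ by
the transition function $s^\la$.

A factorization of $C$ amounts to giving, at each node, a set $I$ and
positive integers $m_i,c_i$ with $\sum m_ic_i=c$; one takes $t_i=s^{c_i}$.
Since the $t_i$ are not zero-divisors, an isomorphism of factorizations
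amounts to bijections of the sets $I$ preserving $m_i$ and $c_i$. By
\re{Ebeta}, $E_\be$ restricts on $P$ to $P_\la$, where
\begin{equation}\label{bary}
(\la,c)=\sum_i c_i\,(\be_i,m_i).
\end{equation}

One special case is $|I|=1$, $m=c$, $t=s$. Here the local model is
$[\Spec\co'/\mu_c]$, where $\co'$ is the henselization of $R[a,b]/(ab-s)$,
a regular local ring of dimension two.
\end{rmk}

\begin{stmt}{Proposition}\label{exist}
After $s$ is replaced by a root, every $G$-bundle on $C^\circ$ extends to
an alcove bundle over $R$.
\end{stmt}

\pf On a regular surface, restriction to the complement of a closed point
is an equivalence on $G$-bundles, since $G$ is reductive
\cite[\S6]{cts}. So at each node the bundle extends from $P$ to
$[\Spec\co'/\mu_c]$. Its type $\mu_c\to G$ can be conjugated into $T$. By
\re{rigid}, the bundle on $P$ is therefore some $P_\la$.

Let $\si$ be the facet containing $\la/c$, with vertices $\be_i/m_i$. Then
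\re{bary} holds for unique positive rational numbers $c_i$. Extracting a
root of $s$ multiplies $\la$, $c$ and the $c_i$ by the same integer, so we
may assume that the $c_i$ are integers at every node. They define a
factorization. Now glue $E_\be$ to the given bundle along $P$. \fp

\begin{stmt}{Proposition}\label{unique}
Let $(C,M,E)$ and $(C,M',E')$ be alcove bundles over $R$. Every isomorphism
$\theta:E|_{C^\circ}\to E'|_{C^\circ}$ extends to a unique isomorphism of
alcove bundles that is the identity on $C$.
\end{stmt}

\pf The question is local at each node. By \re{rigid} we may take $E=E_\be$
and $E'=E_{\be'}$ over $\co$, so that $\theta$ is an isomorphism
$P_\la\to P_{\la'}$. There are three steps: (1) matching the
factorizations, (2) extending $\theta$, and (3) uniqueness.

Step (1). On the cover $\Spec\co'$, the isomorphism $\theta$ becomes an
element $u\in G(\co')$ with
\[ u(\zeta a,\zeta^{-1}b)=\zeta^{\la'}u(a,b)\,\zeta^{-\la}, \]
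where $\zeta$ generates $\mu_c$. Its value $u_0$ at the closed point
conjugates $\zeta^\la$ to $\zeta^{\la'}$. Let $G_\la$ be the identity
component of the centralizer of $\zeta^\la$. Both $T$ and $u_0^{-1}Tu_0$
are maximal tori of $G_\la$, so $u_0\in\dot w\,G_\la$ for some
$\dot w\in N(T)$, representing $w\in W$. Then $\la'=w\la+c\nu$ for some
$\nu\in\La$.

Replace $\be'$ by $(\nu,w)^{-1}\be'$, using the isomorphism $\dot w^{-1}$
of \re{Ebeta}. This replaces $u$ by $\dot w^{-1}u$. So we may assume that
$\la'=\la$ and $u_0\in G_\la$. By \re{bary}, the facets of $\be$ and $\be'$
both contain $\la/c$, so they coincide. Matching their vertices gives a
bijection $I\to I'$ preserving $\be_i$ and $m_i$, and hence $c_i$. We use
it to identify $M$ with $M'$ and $E_\be$ with $E_{\be'}$.

Step (2). The group $G_\la$ is generated by $T$ and the root subgroups
centralizing $\zeta^\la$. Also, $u_0^{-1}u$ takes values in the big cell,
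because $\co'$ is local. Its factors in $T$ and in the root subgroups are
$\mu_c$-equivariant, by their uniqueness. Hence $u$ is a product of
equivariant maps, each with values in $T$ or in a single root subgroup.

A factor of the first kind is an element of $T(\co)$, and so is an
automorphism of $E_\be$. A factor of the second kind is the exponential of
a section over $P$ of a root summand $F_\al$ of the adjoint sheaf. This
summand is flat over $R$, with torsion-free special fiber by \re{tf}. So it
has depth two, and the section extends over $\Spec\co$. By the definition
of $F_\al$, it is then a section of the root line bundle on the Cox curve,
and its exponential is an automorphism of $E_\be$. Thus $\theta$ extends.

Step (3). Consider an automorphism of $(M,E_\be)$ that is the identity over
$P$. It permutes $I$, preserving the $m_i$ and $c_i$; let $\be'$ be the
permuted tuple. We get an isomorphism $E_\be\to E_{\be'}$ taking the
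section $a^\be$ to $a^{\be'}$. So $a^{\be'-\be}$ extends to a regular map
to $T$ near $a=b=0$.

For a character $\chi$ of $T$, put $\ga=\chi(\be'-\be)\in\Z^I$. Then
$a^\ga$ is a semi-invariant that does not vanish at a fixed point of $D$.
So $\ga\in\Z m$, and $a^\ga$ is a power of $x$. Being a unit, it is $1$.
Hence $\be'=\be$, and the permutation is trivial since the vertices are
distinct. What remains is an automorphism of $E_\be$ that is trivial over
the generic point of $R$. It is trivial by flatness. \fp

\section{Semistability}

We encode the adjoint sheaf by the values of all invariant forms on its
global sections. Encoding a sheaf by tensors on its sections is Gieseker's
method \cite{gie77}, and the use of Lie algebra sheaves follows Ramanathan
\cite{ram} and G\'omez-Sols \cite{gs}. Testing a tensor against the
Harder-Narasimhan filtration comes from \cite{glss}. A result close to
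\re{git} is proved in \cite{mcs}; we give a direct proof of the version we
need.

\begin{rmk}{Notation}
Put $d=2g-2+n$. For an integer $\ell\geq2$, let
\[ L=\omega_C(p_1+\dots+p_n)^{\otimes\ell},\qquad N=r(\ell d+1-g),\qquad
H=k^N. \]
Fix $\ell$ so large that
\begin{equation}\label{large}
\ell d\geq3g\qquad\text{and}\qquad\frac N{rd}-\sqrt{2Nd}>d+1.
\end{equation}
Let $\Gamma=\Aut\g$, and let $J=k[\Hom(H,\g)]^\Gamma$, a finitely generated
graded algebra with an action of $GL(H)$.
\end{rmk}

\begin{rmk}{Definition}\label{tensor}
A {\it tensor field} on a stable curve $C$ is a homomorphism of graded
algebras $\tau:J\to\bigoplus_jH^0(C,L^j)$. Equivalently, it is a section of
the bundle over $C$ with fiber $\Spec J$ associated to $L$. Each
$\Gamma$-invariant $j$-linear form $\psi$ on $\g$ gives a map
$\psi_\tau:H^{\otimes j}\to H^0(C,L^j)$, and these maps determine $\tau$.
In particular the Killing form gives
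\[ \kappa_\tau:H\otimes\co_C\longrightarrow H^*\otimes L^2. \]
Define the sheaf $F_\tau$ by letting $F_\tau\otimes L$ be the image of
$\kappa_\tau$.
\end{rmk}

At a geometric point of $C$, the value of $\tau$ comes from some linear map
$H\to\g$, and $\kappa_\tau$ has rank $r$ there exactly when that map is
surjective. The surjections form a $\Gamma$-torsor over the corresponding
open subset of $\Spec J$. So over the open set where $\kappa_\tau$ has rank
$r$, the tensor field defines a $\Gamma$-bundle with adjoint bundle
$F_\tau$.

Since $H^1(L^j)=0$ for $j>0$, tensor fields are parametrized by a closed
cone $Z$ in a graded vector bundle over $\Mb$. Let $Z^{ss}$ be the
complement of the null cone of $SL(H)$. Then
\begin{equation}\label{proj}
[Z^{ss}/GL(H)]\longrightarrow\Proj\co_Z^{SL(H)}
\end{equation}
is a relative good moduli space, and its target is projective over $\Mb$.

The Hilbert-Mumford criterion takes the following form. Say that a basis
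$h_1,\dots,h_N$ of $H$, with rational weights $w_i$, is {\it adapted} to
$\tau$ if, for all $\psi$,
\[ \psi_\tau(h_{i_1},\dots,h_{i_j})\neq0\quad\Longrightarrow\quad
w_{i_1}+\dots+w_{i_j}\le0. \]
Then $\tau$ is semistable if and only if $\sum w_i\le0$ for every adapted
weighted basis. Indeed, if the sum is positive, subtracting the mean gives
a one-parameter subgroup of $SL(H)$ contracting $\tau$ to $0$. Conversely,
the weights of such a subgroup remain adapted after a small positive
constant is added, because $J$ is finitely generated.

\begin{stmt}{Proposition}\label{git}
Let $\tau$ be a semistable tensor field over an algebraically closed field.
Then $F_\tau$ is torsion-free, $\kappa_\tau$ has rank $r$ on $C^\circ$, and
\[ \chi(F_\tau)=r(1-g),\qquad H^1(F_\tau\otimes L)=0,\qquad
H\cong H^0(F_\tau\otimes L). \]
If $C$ is smooth, then $F_\tau$ is a semistable vector bundle.
\end{stmt}

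\pf Step (1). At each generic point $\xi$ of $C$, divide
$H\otimes\co_{C,\xi}$ by the common radical of all the $\psi_\tau$. Let
$F'\otimes L$ be the image of $H\otimes\co_C$ in the sum of these
quotients. Then $F'$ is torsion-free, and the $\psi_\tau$ induce maps
$F'^{\otimes j}\to\co_C$.

If $\tau$ comes from $\phi:H\to\g$ at a geometric point over $\xi$, then
the radical contains $\ker\phi$. So $F'$ has rank at most $r$ at $\xi$. If
the rank is $r$, then $\phi$ is surjective and the radical is the kernel of
$\kappa_\tau$.

Step (2). Let $C_\xi$ be the normalization of the component containing
$\xi$, and write $\deg L|_{C_\xi}=\ell d_\xi$. Thus $d_\xi\geq1$ and
$\sum d_\xi=d$. Let $F_\xi$ be the pullback of $F'$ to $C_\xi$ modulo
torsion, and let $F_\xi^{\geq\mu}$ be its Harder-Narasimhan filtration.
Filter $H$ by
\[ H^{\geq\nu}=\{h\in H\mid h\text{ lies in }
F_\xi^{\geq\nu d_\xi}\otimes L\text{ for all }\xi\}. \]
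In characteristic zero the minimal slope is additive under tensor products.
So a nonzero map $\bigotimes_iF_\xi^{\geq\nu_id_\xi}\to\co_{C_\xi}$ forces
$\sum\nu_i\le0$. Hence any basis splitting this filtration is adapted to
$\tau$, when weighted by the indices $\nu$. Vectors mapping to zero in
$F'\otimes L$ could be given arbitrarily large weights. By semistability,
$H\to H^0(F'\otimes L)$ is therefore injective, and the weights have sum at
most $0$.

Step (3). List the Harder-Narasimhan slopes of all the $F_\xi$, with
multiplicity, as $\nu_qd_q$, where $d_q=d_\xi$ if the index $q$ belongs to
$\xi$. The slopes $d_q(\nu_q+\ell)$ of the bundles $F_\xi\otimes L$ are
nonnegative, as these bundles are globally generated.

A semistable bundle of rank $\rho$ and slope $\mu\geq0$ has
$h^0\le\rho(\mu+1)$. Each graded piece of $H$ injects into the sections of
the corresponding graded pieces of the $F_\xi\otimes L$. We can therefore
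distribute its dimension among the indices $q$, obtaining real numbers
$n_q\geq0$ with
\[ \sum n_q=N,\qquad n_q\le d_q(\nu_q+\ell)+1,\qquad\sum n_q\nu_q\le0. \]
It follows that $\sum n_q(n_q-1)/d_q\le\ell N$, and so
$\sum n_q^2/d_q\le(\ell+1)N$.

Add dummy indices with $n_q=0$ until each $\xi$ has exactly $r$ indices.
Then $\sum d_q=rd$. With $\bar n=N/rd=\ell+(1-g)/d$, we get
\[ \sum_q\frac{(n_q-\bar nd_q)^2}{d_q}=\sum_q\frac{n_q^2}{d_q}-\bar nN
\le\Bigl(1+\frac{g-1}d\Bigr)N\le2N. \]
By \re{large}, every $n_q\geq\bar n-\sqrt{2Nd}>d+1$. So there are no dummy
indices. Hence $F'$ has rank $r$ on every component, and $F'=F_\tau$ by
Step (1).

Moreover, all slopes of the $F_\xi\otimes L$ exceed $d$. Since $\omega_C$
has degree at most $d$ on each component, $\Hom(F'\otimes L,\omega_C)=0$.
That is, $H^1(F'\otimes L)=0$.

Step (4). The Killing form embeds $F'$ in
$F'^\vee=\mathcal{H}om(F',\co_C)$, with cokernel of finite length. By
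duality, $\chi(F')+\chi(F'^\vee)=2r(1-g)$. Hence $\chi(F')\le r(1-g)$, and
\[ N\le h^0(F'\otimes L)=\chi(F')+r\ell d\le N. \]
Equality holds throughout. So $H=H^0(F'\otimes L)$ and $F'\cong F'^\vee$.
The latter shows that $\kappa_\tau$ has rank $r$ on $C^\circ$.

If $C$ is smooth, the graded pieces of $F'\otimes L$ have no $H^1$, so
their sections are exactly the graded pieces of $H$. The slopes
$\mu_q=\nu_qd$ of $F'$ have sum zero. Hence Step (2) gives
\[ 0\geq\sum\mu_q(\mu_q+\ell d+1-g)=\sum\mu_q^2, \]
and $F'$ is semistable. \fp

\begin{rmk}{Definition}\label{ss}
Consider the open substack of $\BB$ where $F\otimes L$ is globally
generated and $H^1(F\otimes L)=0$ on each geometric fiber. There
$h^0(F\otimes L)=N$, since $F$ is flat and smooth curves are dense in
$\BB$. A basis $H\cong H^0(F\otimes L)$ determines a tensor field $\tau$,
by evaluating the invariant forms. The alcove bundle is {\it semistable} if
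it belongs to this substack and $\tau$ is semistable. This defines an open
substack $\BB^{ss}\subset\BB$.
\end{rmk}

\begin{rmk}{Remark}\label{recover}
In the situation of \re{ss}, over any noetherian base, $\tau$ determines
$F$ as a sheaf of Lie algebras, together with the map $H\to H^0(F\otimes L)$.
Indeed, the Killing form defines a map $F\otimes L\to H^*\otimes L^2$. It
is injective on each fiber by \re{tf}, and so it is injective. Thus
$F=F_\tau$. The bracket is then determined by the invariant form
$\kappa([u,v],w)$.
\end{rmk}

\begin{stmt}{Proposition}\label{generic}
On a smooth curve, a $G$-bundle is semistable in the sense of \re{ss} if
and only if it is semistable in the usual sense.
\end{stmt}

\pf The usual semistability of $E$ is equivalent to that of the vector
bundle $F=\ad E$ \cite{ram}. So one implication is contained in \re{git}.

Conversely, let $F$ be semistable. Since $\ell d\geq3g$, the bundle
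$F\otimes L$ is globally generated with no $H^1$. A subbundle of rank $j$
has at most $jN/r$ sections. For each of its Harder-Narasimhan quotients
has slope $\mu\le\ell d$, and the ratio of $h^0$ to rank is $\mu+1-g$ if
$\mu>2g-2$, and at most $2g$ otherwise.

Take an adapted weighted basis with $w_1\geq\dots\geq w_N$. Let
$i_1<\dots<i_r$ be the indices at which the generic rank of the span of
$h_1,\dots,h_i$ increases. The Gram determinant of $h_{i_1},\dots,h_{i_r}$
for the Killing form is nonzero, so $\sum_jw_{i_j}\le0$. By the bound on
sections, $i_{j+1}\le jN/r+1$. Hence
$\sum_iw_i\le(N/r)\sum_jw_{i_j}\le0$. \fp

\section{The moduli space}

Let $Y\to\BB^{ss}$ be the $GL(H)$-torsor of bases of $H^0(F\otimes L)$. It
is a smooth quasi-separated stack with an equivariant morphism
$f:Y\to Z^{ss}$. Let $Y^\circ$ be its dense open substack lying over $\Mo$.

\begin{stmt}{Theorem}\label{finite}
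The stack $Y$ is Deligne-Mumford, and $f$ is proper and quasi-finite.
\end{stmt}

\pf We show (1) that $f$ is locally quasi-finite with unramified diagonal,
(2) that it is separated, (3) that it is quasi-compact, and (4) that it is
proper. We may work \'etale locally on $Z^{ss}$, and so assume that it is
an affine scheme.

In Steps (2) and (4) we use the refined noetherian valuative criteria
\cite[More on Morphisms of Stacks]{stacks}. These say that it suffices to
test discrete valuation rings whose generic point maps to a given dense
open substack, here $Y^\circ$. The rings may be taken to be $R=K[[s]]$ as
in \S4.

Step (1). A geometric fiber of $f$ lies over a fixed curve $C$. Only
finitely many isomorphism classes of factorizations of $C$ carry alcove
bundles. Stratify the fiber by the preimages of their residual gerbes in
the fiber of $\fA$ over $C$.

A tangent vector to a stratum is a first-order deformation in which $(C,M)$
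and $\tau$ are constant. By \re{recover}, the deformation of the sheaf of
Lie algebras $F$ is then trivialized, compatibly with the basis. By
\re{unram}, the tangent vector is zero. An infinitesimal automorphism
preserves the basis, so it acts trivially on $F$, and is trivial by
\re{unram} again. Thus each stratum is discrete with finite \'etale
stabilizers.

Step (2). Take two $R$-points of $Y$ with the same image $\tau$, and an
isomorphism between their generic fibers, which lie in $Y^\circ$. On
$C^\circ$, both $G$-bundles $E$ and $E'$ induce the $\Gamma$-bundle defined
by $\tau$. The homomorphism $G\to\Gamma$ is finite. So the isomorphisms
$E\to E'$ inducing the identity of this $\Gamma$-bundle form a finite
$C^\circ$-scheme. As $C^\circ$ is normal, the given generic section extends
over $C^\circ$. By \re{unique} it extends uniquely to an isomorphism of
alcove bundles. This preserves the bases, since it does so generically.

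Step (3). Semistable $G$-bundles on the curves in $\Mo$ form a bounded
family, so $Y^\circ$ is of finite type by \re{generic}. Let $\overline Y$
be the normalization of $Z^{ss}$ in the function fields of the components
of $Y^\circ$. It is finite over $Z^{ss}$.

By Steps (1) and (2), every quasi-compact open substack of $Y$ containing
$Y^\circ$ has a coarse moduli space. That space is normal, and is separated
and quasi-finite over $Z^{ss}$. By Zariski's main theorem it is an open
subscheme of $\overline Y$. Since $\overline Y$ is noetherian, an
increasing sequence of such substacks is eventually constant. Hence $Y$ is
quasi-compact.

Step (4). Let $\tau\in Z^{ss}(R)$, and suppose that its generic point is
lifted to $Y^\circ$. By \re{git}, $\tau$ defines a $\Gamma$-bundle on
$C^\circ$, and we are given a lifting of its structure group to $G$ on the
generic fiber.

The reduction to the identity component $G/Z_G$ of $\Gamma$ is a section of
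a finite \'etale cover, so it extends over $C^\circ$. The liftings from
$G/Z_G$ to $G$ form a $Z_G$-gerbe. \'Etale locally, the given lifting is
thus a $Z_G$-torsor on the complement of the smooth divisor $s=0$. By
Abhyankar's lemma it extends, uniquely, once $s$ is replaced by its
$|Z_G|$-th root. We obtain a $G$-bundle on $C^\circ$. By \re{exist}, after
a further base change, it extends to an alcove bundle $(C,M,E)$.

It remains to see that this gives a point of $Y$ over $\tau$. The sheaf
$F_\tau$ is flat over $R$, being a subsheaf of a vector bundle. Its special
fiber surjects onto $F_{\tau_0}$, where $\tau_0$ is the special fiber of
$\tau$. By \re{git}, applied to both fibers of $\tau$, these two sheaves
have the same Hilbert polynomial. So they are equal, and $F_\tau$ has depth
two at the nodes. The adjoint sheaf $F$ has depth two as well, by \re{tf}.
The two agree on $C^\circ$, so $F=F_\tau$.

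By \re{git}, $F\otimes L$ is therefore globally generated with no $H^1$,
and $H$ gives a basis of its sections. The resulting tensor field agrees
with $\tau$ on the generic fiber, so it equals $\tau$. \fp

\begin{stmt}{Corollary}\label{main}
Theorem {\rm A(b)} holds.
\end{stmt}

\pf By \re{finite}, the morphism $\BB^{ss}=[Y/GL(H)]\to[Z^{ss}/GL(H)]$ is
proper and quasi-finite, with finite relative stabilizers. In
characteristic zero its direct image functor is therefore exact and
preserves coherence. The same is true of \re{proj}
\cite[Theorem 4.16]{alper}. So the direct image of the structure sheaf of
$\BB^{ss}$ is a finite algebra on $\Proj\co_Z^{SL(H)}$, and its spectrum
$\Ub$ is a relative good moduli space. In particular $\Ub$ is projective
over $\Mb$.

Good moduli spaces commute with base change and inherit flatness
\cite[4.7, 4.16]{alper}. So $\Ub$ is flat over $\Mb$, and by \re{generic}
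its fiber over a smooth curve is the moduli space of semistable
$G$-bundles. By the slice theorem \cite{ahr}, $\Ub$ is \'etale locally the
quotient of a smooth affine variety by a reductive group. Such quotients
have rational singularities \cite{boutot}. \fp

\section{Proper orbifolds of parabolic bundles}

Gieseker's original degeneration has no strictly semistable points, so its
moduli space itself has normal crossings. For a general group, strictly
semistable points can be removed by a parabolic structure.

\begin{stmt}{Theorem}\label{orbifold}
Let $G$ be simply connected and $n\geq1$. Every point of $\Mb$ has an
\'etale neighborhood $S$ carrying a smooth Deligne-Mumford stack $\PP$,
proper, flat and log smooth over $S$, with normal crossings boundary and
with coarse moduli space projective over $S$. Over a smooth curve, $\PP$ is
the stack of stable parabolic $G$-bundles, for a generic small weight at
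$p_1$.
\end{stmt}

\pf Choose an affine $S$ over which the nodes $e$, and the two branches at
each of them, are labeled. Since $G$ is simply connected, $\widetilde W$ is
the affine Weyl group. So each vertex is equivalent to a unique vertex $v$
of the fundamental alcove, and distinct vertices of a facet are
inequivalent. Hence there are Cartier divisors $\Delta_{e,v}$ on
$\BB^{ss}_S$, given locally by the individual equations $t_i=0$.

Let $\FF\to\BB^{ss}_S$ be the bundle of Borel reductions at $p_1$. A
character $\chi$ of $T$ and integers $c_{e,v}$ define a line bundle
\[ \mathcal L=\co(\chi)\otimes\co\Bigl(\sum c_{e,v}\Delta_{e,v}\Bigr) \]
on $\FF$. It is ample relative to $\BB^{ss}_S$ for $\chi$ in an open Weyl
chamber. Let $\PP\subset\FF$ be its semistable locus relative to
$\Ub\times_{\Mb}S$. By relative geometric invariant theory
\cite[\S13]{alper}, $\PP$ has a good moduli space projective over $S$. By
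\re{smooth} it is smooth over $\fA$, which gives the local assertions.

A homomorphism from $\G_m$ to the automorphism group of a point of $\FF$
acts on the fiber of $\mathcal L$ with a weight that is linear in
$(\chi,c)$. At a semistable point this weight is zero. We claim that the
linear form is nonzero whenever the homomorphism is nontrivial. Suppose it
vanishes identically. Then $\G_m$ acts trivially on each $t_i$, so it acts
by automorphisms of $E$ over the identity of $\X$. At $p_1$ it acts through
a Borel subgroup and is killed by every character, so it acts trivially
there. The conjugacy class of a cocharacter is locally constant, and $\X$
is connected. So it acts trivially everywhere, proving the claim.

Now $\FF=[Y'/GL(H)]$, where $Y'$ is a separated Deligne-Mumford stack of
finite type. A maximal torus of $GL(H)$ acts on its coarse moduli space
with finitely many stabilizers, and their fixed loci have finitely many
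components. Choose a nontrivial cocharacter in each positive-dimensional
stabilizer. We get a finite set of nonzero linear forms such that, at every
point of $\FF$ whose automorphism group contains $\G_m$, one of them occurs
up to a nonzero multiple.

Choose $(\chi,c)$ outside their kernels. The closed points of $\PP$ have
reductive stabilizers containing no $\G_m$, so these stabilizers are
finite. By the slice theorem \cite{ahr}, $\PP$ is then a quotient of an
affine scheme by a finite group, \'etale locally on its good moduli space.
So it is Deligne-Mumford and proper over that space.

Over a smooth curve the divisors $\Delta_{e,v}$ are absent. The
Hilbert-Mumford criterion then requires $E$ to be semistable, and tests the
flag against $\chi$ on the parabolic reductions of degree zero. This is
parabolic semistability for a sufficiently small multiple of $\chi$; compare
\cite{heinloth}. \fp

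\section{Relationship with bundles on chains}

The remarks in this section are not used above.

Order the set $I$. In the local model, consider the open substack where,
for some $i$, we have $a_j\neq0$ for all $j<i$ and $b_j\neq0$ for all
$j>i$. On the $i$th of these open sets, the group $D$ can be used to make
those coordinates equal to $1$. What remains is the twisted node
$[\{a_ib_i=t_i\}/\mu_{m_i}]$. So this open substack is a family of twisted
curves, in which the node of $C$ is replaced by a chain with $|I|$ nodes of
orders $m_i$. An alcove bundle restricts to a bundle on the chain, with
isotropy $\be_i$ at the $i$th node. These are objects of the kind studied
in \cite{mt,solis}.

For example, let $G=SL_2$. The alcove has the vertices $0$ and
$\al^\vee/2$, so $m=(1,2)$. Over a curve with one node, the fiber of $\BB$
has the local equation $t_0t_1^2=0$. Its generic points are bundles on the
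nodal curve itself, and bundles on the twisted curve with isotropy $-1$.
Along the intersection $t_0=t_1=0$, the chain has an ordinary node at one
end and a node of order two at the other. To say which end is which is to
choose a branch of the node of $C$, and monodromy in $\Mb$ can exchange the
branches of a nonseparating node. The Cox curve contains both chains, and
so it requires no such choice.

\end{document}
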